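# Approximate Data Structures for Dynamic Matching in Constant Worst-Case Time

Claude

*Autonomous unpublished manuscript*

## Abstract

We show that a $(2+\epsilon)$-approximate maximum matching of a general graph can be maintained under edge insertions and deletions in constant worst-case time per update, for every fixed $\epsilon>0$. The approximation guarantee always holds. The time bound holds with high probability, even against an adversary who sees the entire state of the algorithm. Previous constant bounds were amortized, and previous worst-case bounds were polylogarithmic. A deterministic variant takes $O(\log n)$ worst-case time, and constant time if the maximum matching has polylogarithmic size.

The method comes from the approximate data structures of Matias, Vitter, and Young: accept a small error, round until the universe is polylogarithmic, and operate on whole words. We use it once to maintain a fractional matching and again to round it.

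## 1 Introduction

A dynamic matching structure represents a graph on $n$ vertices together with a matching $M$. It supports the insertion and deletion of edges, and after each update it reports the changes to $M$. It is $\rho$-approximate if $|M|\ge\mu/\rho$, where $\mu$ is the current size of a maximum matching.

Ratio $2$ or $2+\epsilon$ is attainable in constant *amortized* time [19, 23], and in polylogarithmic *worst-case* time [1, 3, 10, 15, 23]. To our knowledge it has remained open whether any constant ratio is attainable in constant worst-case time, even against an adversary who fixes the updates in advance.

We answer this question for ratio $2+\epsilon$ and adaptive adversaries. For $1/\log n\le\epsilon\le1$, our worst-case times per update are as follows:

| | Las Vegas | deterministic | deterministic, $\mu\le\mathrm{polylog}(n)$ |
|---|---|---|---|
| time | $O(\epsilon^{-5})$ | $O(\epsilon^{-5}\log n)$ | $O(\epsilon^{-5})$ |

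### 1.1 Description of the data structure

Matias, Vitter, and Young [16] truncate the keys of a priority queue to short floating-point numbers. Only polylogarithmically many keys remain, so a few bit-vectors support every operation in constant time. Our structure has two layers built on this idea.

The first layer is a fractional matching. Each endpoint of an edge makes a floating-point *bid* for it, and the edge's weight is the smaller bid. Each vertex keeps its bids in approximate priority queues and moves them one floating-point unit at a time. One update may start a long cascade of moves. However, any $t$ consecutive updates cause only $O_\epsilon(t+\mu)$ moves.

The second layer extracts an integral matching in $O_\epsilon(\mu)$ time. If $\mu$ is large, sampling edges by weight succeeds with high probability. If $\mu$ is small, sampling is too unreliable, and there is no time to repeat it. In that case, weights below $1/\mathrm{polylog}(n)$ can be rounded up with little harm. We lay out the edges as intervals on a *timeline* of polylogarithmic length, whose points play the role of random seeds. Operations on words evaluate many seeds at once, so good ones can be found deterministically.

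An extracted matching stays useful for $\epsilon\mu$ updates. That is enough time to process the waiting updates and extract the next one.

### 1.2 Outline

Section 2 derives the results from the guarantee of the data structure. Section 3 discusses earlier work, and Section 4 fixes the model. Section 5 constructs and analyzes the data structure. Section 6 lists what remains open.

## 2 Applications

We use the following guarantee, proved as Lemma 5.1. The data structure can apply a batch of $t\ge1$ updates, and then extract a matching of size at least $(1-105\epsilon)\mu/2$, in total time
$$A\,(t+\mu),\qquad A=O(h/\epsilon^4).$$
Here $\mu$ refers to the graph after the batch, and $h$ depends on the variant. In all proofs, $\epsilon\le1/256$ is a power of two with $1/\epsilon=O(\log n)$. The theorems follow by rescaling $\epsilon$.

### 2.1 Matching in constant time

**Theorem 2.1.** *A $(2+\epsilon)$-approximate maximum matching of a fully dynamic graph can be maintained in $O(\epsilon^{-5})$ worst-case time per update. The approximation guarantee always holds. Against an adaptive adversary, the probability that any of the first $T$ updates exceeds the time bound is at most $T\cdot n^{-\Omega(\log n)}$.*

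**Analysis.** We use the randomized variant, which has $h=O(1)$. Let $\mu_s$ be the maximum matching size after update $s$. One update changes it by at most one.

Updates wait in a buffer and are processed by background *jobs*. The jobs maintain a matching $M^\circ$. A deletion immediately flags the record of its edge, and the output $M$ consists of the unflagged edges of $M^\circ$. A reinserted edge gets a new record.

A job started at update $s$ takes the whole buffer as its batch and works on the graph as it was after update $s$. It does the following.

1. It applies the batch and removes from $M^\circ$ the edges deleted in the batch.
2. It extracts a matching $M'$.
3. It augments $M^\circ$ along each path component of $M^\circ\oplus M'$ that has more edges in $M'$. It walks from one end of the path, exchanging one edge at a time.

Step 3 takes $O(\mu_s)$ time, never decreases $|M^\circ|$, and ends with $|M^\circ|\ge|M'|$. We absorb its cost into $A$.

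On each update, we run the job in progress, if any, for $4A/\epsilon$ steps. If no job is then in progress, we start one and run it for $4A/\epsilon$ steps. The update time is therefore $O(h/\epsilon^5)$.

We claim that a job started at update $s$ has a batch of size $t\le1+\epsilon\mu_s$, and finishes at an update $s'$ with
$$s'-s\le\tfrac34\epsilon\mu_s .$$
Given the bound on $t$, we have $s'-s<\frac\epsilon4(t+\mu_s)\le\frac\epsilon4(1+2\mu_s)$. This implies the second bound, since $s'-s$ is an integer. If $s'=s$, the next batch has size one. Otherwise it has size $s'-s\le\frac34\epsilon\mu_s\le\epsilon\mu_{s'}$. The claim follows by induction.

Consider the state after update $r$. If no job is in progress, the last job worked on the current graph, and $|M|\ge(1-105\epsilon)\mu_r/2$.

Otherwise, let the current job have started at $s$. It did not finish at once, so $\epsilon\mu_s\ge1$. The previous job worked on the graph after update $s-t$, and
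$$r-(s-t)\le 1+2\epsilon\mu_s\le3\epsilon\mu_s\le4\epsilon\mu_r .$$
Each update since $s-t$ has cost the output at most one edge. Hence
$$|M|\ge(1-105\epsilon)(1-4\epsilon)\mu_r/2-4\epsilon\mu_r\ge(1-117\epsilon)\mu_r/2 .$$

Finally, an extraction reports failure with probability $n^{-\Omega(\log n)}$. In that event we immediately compute a maximal matching of the job's graph, exceeding the time bound, and use it as $M'$. A job's graph is fixed before its random bits are drawn, so the failure bound holds conditionally on the past. At most one job starts per update, and a union bound completes the proof. ∎

### 2.2 Deterministic matching

**Theorem 2.2.** *A $(2+\epsilon)$-approximate maximum matching of a fully dynamic graph can be maintained deterministically in $O(\epsilon^{-5}\log n)$ worst-case time per update. If $\mu\le\log^c n$ at all times, for a known constant $c$, the time is $O(\epsilon^{-5})$.*

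**Analysis.** Use the same schedule with the deterministic variants of Lemma 5.1. They have $h=O(\log n)$ and $h=O(1)$, respectively, and never fail. ∎

## 3 Related work

The study of dynamic approximate matching in polylogarithmic time began with Onak and Rubinfeld [18].

**Amortized bounds.** Baswana, Gupta, and Sen [2] maintain a maximal matching in logarithmic amortized time, and Solomon [19] does so in constant amortized time. Both assume an oblivious adversary.

The closest result to Theorem 2.1 is due to Wajc [23]. He obtains ratio $2+\epsilon$ in $\mathrm{poly}(1/\epsilon)$ amortized time against an adaptive adversary, with both guarantees in expectation. Bhattacharya, Kiss, Sidford, and Wajc [8] round fractional bipartite matchings with high probability against such an adversary in $O_\epsilon(\mathrm{poly}(\log\log n))$ amortized time. They also give extensions to general graphs.

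**Worst-case bounds.** Polylogarithmic worst-case time was achieved against oblivious adversaries in [1, 3, 10] and against adaptive ones in [23]. Kiss [15] achieved it deterministically, following the amortized rounding of Bhattacharya and Kiss [7]. Theorem 2.2 reduces the deterministic bound to a single logarithm. Keeping a matching exactly maximal without randomness is a harder problem; see Chuzhoy, Khanna, and Song [11].

**Fractional matchings.** Our first layer descends from the level hierarchy of Bhattacharya, Henzinger, and Italiano [5]. Bhattacharya and Kulkarni [9] obtained $O(\epsilon^{-2})$ amortized time for that hierarchy. We borrow their insight that a disturbance costs geometrically less as it moves toward heavier edges. We need a bound for every window of updates, which does not follow from an amortized bound. The published worst-case bounds for this primal-dual approach are $O_\epsilon(\log^3n)$ [6] and $O_\epsilon(\log n)$ [22].

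**Other borrowed ideas.** Recomputing every $\epsilon\mu$ updates is due to Gupta and Peng [14], and changing the output gradually is due to Solomon and Solomon [21]. Sampling a sparse subgraph from a fractional matching appears in [1, 23].

Our timeline generalizes the edge colorings that Wajc uses for sampling. We search it by a tree descent like the one used for dynamic edge coloring in [4], combined with the classical method of conditional expectations. Keeping an edge only when both endpoints select it is an idea from [20].

## 4 Model of computation

We use a RAM with words of $w=\Omega(\log n)$ bits. Arithmetic, bitwise operations, finding the most significant bit, and drawing a random word take unit time.

The graph is simple and initially empty, and $n$ is sufficiently large. The adversary sees the memory and all past random bits. We use polynomial space, with arrays instantiated in constant time by the standard lazy method. The only preprocessing is the construction of tables, in $n^{o(1)}$ time.

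Let $\delta=\epsilon/16$, and let
$$\mathbb F=\{(1+j\delta)2^i : i\in\mathbb Z,\ j=0,\dots,1/\delta-1\}$$
be the set of floating-point numbers. Write $a^-$ and $a^+$ for the neighbors of $a$ in $\mathbb F$. Then
$$(2a)^+=2a^+,\qquad \delta a^+/2\le a^+-a\le\delta a .$$

The structure of [16] stores a multiset of keys from $[1,U]$. It supports insertion, deletion, minimum, and maximum as if the keys were truncated to $\mathbb F$. It is deterministic and takes $O(1+\log\log_w(\delta^{-1}\log U))$ time per operation. Our keys lie in $\mathbb F\cap[1/(4n),2]$, so after scaling by a power of two its answers are exact and take constant time.

For edge weights $x$, we write $x(v)$ for the total weight at $v$. We write $(r)_+$ for $\max(r,0)$.

## 5 Fast approximate data structures

The structure supports two operations:

- $\mathrm{Apply}(\textit{batch})$ performs a sequence of updates.
- $M'\leftarrow\mathrm{Extract}()$ returns a matching of the resulting graph.

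**Lemma 5.1.** *Applying $t\ge1$ updates and then extracting takes $O(h(t+\mu)/\epsilon^4)$ time and yields a matching of size at least $(1-105\epsilon)\mu/2$. There are three variants:*

1. *a randomized one with $h=O(1)$, in which an extraction reports failure with probability $n^{-\Omega(\log n)}$;*
2. *a deterministic one with $h=O(\log n)$;*
3. *a deterministic one with $h=O(1)$, provided $\mu\le\log^cn$.*

The rest of this section proves the lemma.

### 5.1 The fractional matching

**Lemma 5.2.** *One can maintain a vertex set $C$, a* cap *$c_v\in\mathbb F$ for each $v\in C$, and for each edge a weight $x_e\in\mathbb F$ and an endpoint in $C$ called its* keeper, *such that after each update:*

- *(a) $x(v)\le1$ for every $v$, and $x(v)\ge1-3\epsilon$ for $v\in C$;*
- *(b) $x_e\le c_v$ for each endpoint $v\in C$ of $e$, and $x_e\ge c_v^-$ if $v$ is its keeper.*

*Any $t$ consecutive updates take $O(t/\epsilon^3+|C|/\epsilon)$ deterministic time, where $C$ is the set after the last of them.*

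Three consequences will be used repeatedly:

- A vertex $v$ keeps at most $2/c_v$ edges.
- Every edge has a keeper, so $\sum_e x_e\le|C|$.
- The vertices of a maximum matching cover all edges, so $\sum_ex_e\le2\mu$. By (a), $|C|\le5\mu$.

**Bids.** Vertices outside $C$ have cap $\infty$. Each endpoint $v$ of an edge $e=vu$ has a bid $b_v(e)\in\mathbb F$. We say that $v$ is *pinned* on $e$ if $b_v(e)=2b_u(e)$. We maintain two invariants:

- (I1) $b_v(e)\le\min\{c_v,\,2b_u(e)\}$.
- (I2) If $v$ is not pinned on $e$, then $c_v<\infty$ and $b_v(e)\in\{c_v^-,c_v\}$.

The weight $x_e$ is the smaller bid. The keeper is the endpoint making that bid, with ties broken by index. The keeper is never pinned, so (b) follows from the invariants.

The *share* of $e$ at $v$ is $x_e+\epsilon b_v(e)$. The *load* $W_v$ is the sum of the shares at $v$, so
$$x(v)\le W_v\le(1+2\epsilon)x(v).$$
Put $\sigma_v=(1-W_v)/c_v$, which is $0$ if $c_v=\infty$. Call $v$ *overloaded* if $W_v>1$, and *hungry* if $\sigma_v>8\delta$.

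Each vertex has one approximate priority queue for all its bids and another for its unpinned bids. The hungry vertices are kept in a list.

**Operations.**

*Relieve$(v)$.* While $v$ is overloaded, do the following. Reset $c_v$ to the largest bid of $v$, and let $e=vu$ be an edge with that bid. Set $b_v(e)\leftarrow c_v^-$, and then $b_u(e)\leftarrow\min\{b_u(e),2b_v(e)\}$.

*Feed$(v)$, for hungry $v$.* If $v$ is pinned on all its edges, set $c_v\leftarrow\infty$ and return. Otherwise, let $a$ be its smallest unpinned bid, made on $e=vu$. Set $c_v$ and $b_v(e)$ to $a^+$. If $u$ was pinned on $e$, set $b_u(e)\leftarrow\min\{c_u,2a^+\}$. Then call Relieve$(u)$.

*Inserting $e=uv$.* For each endpoint, take the larger of its largest bid and its slack $1-W$ rounded down to a power of two. (A missing bid or zero slack counts as $0$.) If this number is below the endpoint's cap, make it the cap. Set
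$$b_u(e)=\min\{c_u,2c_v\},\qquad b_v(e)=\min\{c_v,2c_u\}.$$
Then relieve $u$ and relieve $v$.

*Deleting $e$.* Remove the edge.

After each update, we feed hungry vertices until none remains.

These operations preserve the invariants. A cap is never lowered below a bid of its vertex. A finite cap rises to the next grid point only when every unpinned bid equals the old cap, and it becomes infinite only when there is no unpinned bid. Every new or changed bid is pinned or lies in $\{c^-,c\}$ for its vertex's cap $c$. A pinned bid that becomes unpinned without changing equals its cap. Finally, an unpinned bid $a$ satisfies $a^+\le2b_u(e)$, so it may be raised.

**Analysis.** A *step* moves a bid of some vertex $v$ between $a$ and $a^+$, in either direction, while $c_v=a^+$. Let $\Delta=a^+-a$. Let $r$ be the bid of the other endpoint $u$ when $v$ bids $a^+$, so that $c_u\ge r$. There are three cases:

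| bid of $u$ | change in $W_v$ | change in $W_u$ |
|---|---|---|
| stays at $r\le a$ | $\epsilon\Delta$ | $0$ |
| stays at $r\ge a^+$ | $(1+\epsilon)\Delta$ | $\Delta$ |
| moves between $2a$ and $r=2a^+$ | $(1+\epsilon)\Delta$ | $(1+2\epsilon)\Delta$ |

Let $d_v$ and $d_u$ be the absolute changes in load. In every case,
$$\frac{d_v}{c_v}\le2\delta,\qquad \frac{d_u}{r}\le\delta,\qquad \frac{d_v}{c_v}-\frac{d_u}{r}\ge\frac{\epsilon\delta}2. \tag{1}$$

Define $\psi_v=\max\{-\sigma_v,\ \sigma_v-8\delta\}$ and $\Phi=\sum_v\psi_v$. Then $\psi_v=0$ outside $C$, and $\Phi\ge-4\delta|C|$ at all times. Between updates, $\Phi\le0$. We show that each step made by Feed, including those in its call to Relieve, lowers $\Phi$ by at least $\epsilon\delta/4$.

*The raising step.* Increasing $c_v$ can only decrease $\sigma_v$, and it leaves $\sigma_v>6\delta$. By (1), we still have $\sigma_v\ge4\delta$ after the step. So $v$ is not overloaded, and $\psi_v$ falls by at least $d_v/c_v$.

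If $u$ does not become overloaded, $\psi_u$ rises by at most $d_u/r$. Otherwise, let $s\ge0$ be its previous slack. Let $c'\ge r$ be its cap after the first reset in Relieve. This is at most its old cap, so $\psi_u$ was at least $-s/c'$. It is now $(d_u-s)/c'$. Again it has risen by at most $d_u/r$, and it is at most $\delta$. By (1), $\Phi$ falls by at least $\epsilon\delta/2$.

*The lowering steps that follow.* Such a step at $u$ starts with $\sigma_u<0$ and ends with $\sigma_u\le2\delta$. Thus $\psi_u$ falls by the change in $W_u$ divided by $c_u$. By (1), $\Phi$ falls by at least $\epsilon\delta/2$. No load increases.

The next reset, if there is one, lowers $c_u$ by at most one grid point. This raises $\psi_u\le\delta$ by at most $\delta^2\le\epsilon\delta/4$. Hence $\psi_u\le\delta$ is preserved, and the net decrease in $\Phi$ is at least $\epsilon\delta/4$.

Setting a hungry vertex's cap to $\infty$ also lowers $\Phi$. We charge its time to the step or update that made the vertex hungry.

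*Updates.* A deletion raises $\Phi$ by at most $2(1+\epsilon)$.

For an insertion, let $c$ be the cap of an endpoint $u$ just before the edge is added. Either $u$ has slack at least $c$, or some old edge has bid at least $c$ at $u$, and hence share at least $c/2$. The new edge overloads $u$ by at most $2c$, and shares only decrease while the endpoints are relieved.

Suppose all bids of $u$ have fallen to $c/8$ or less. Then each share at $u$, including the new one, is at most $c/4$. In either of the two cases, $u$ is not overloaded. So every step of Relieve$(u)$ lowers a bid greater than $c/8$, and removes at least $\epsilon\delta c/16$ from $W_u$. The insertion therefore makes $O(1/(\epsilon\delta))$ steps before feeding begins.

Each of these steps raises $\sigma$ at the other end of its edge by at most $\delta$. The endpoints of the new edge have $\sigma\le2$ once their caps are set, and $\sigma\le2\delta$ after any step of their own. So the insertion raises $\Phi$ by $O(1/\epsilon)$.

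Over $t$ consecutive updates, the number of steps is thus at most
$$O\!\left(\frac t{\epsilon\delta}\right)+\frac{O(t/\epsilon)+4\delta|C|}{\epsilon\delta/4}=O\!\left(\frac t{\epsilon^3}+\frac{|C|}\epsilon\right).$$

*Range of the keys.* After a raising step, $v$ is not overloaded, so $x_e\le1$ and both bids are at most $2$. It follows by induction that all bids and finite caps are at most $2$.

An overloaded vertex has a bid above $1/(2n)$. A vertex with slack below $1/2$ has a bid of at least $1/(4n)$. Hence no bid or cap falls below $1/(4n)$, and each step takes constant time by Section 4.

Between updates, every $v\in C$ has $1\ge W_v\ge1-8\delta c_v\ge1-\epsilon$. This gives (a) and proves Lemma 5.2. ∎

### 5.2 From a sketch to a matching

Let $\theta=\epsilon^3/4$ and $S=\{v\in C:c_v\le\theta\}$. For edge weights $z\ge0$, define
$$\mathrm{val}(z)=\sum_{v\in S}z(v)-2\sum_v\bigl(z(v)-1-2\epsilon\bigr)_+ .$$
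A *sketch* is a vector $z$ with $O(|C|/\epsilon^2)$ nonzero entries, each at most $2\epsilon^2$, such that $\mathrm{val}(z)\ge|S|-17\epsilon|C|$.

We use two published results.

- Edmonds [13]: a fractional matching is a convex combination of matchings if, for every odd $k$, each set of $k$ vertices spans weight at most $(k-1)/2$.
- Duan and Pettie [12]: a $(1-\epsilon)$-approximate maximum weight matching in a graph with $m$ edges can be found deterministically in $O(m\epsilon^{-1}\log\epsilon^{-1})$ time.

**Lemma 5.3.** *Given a sketch, a matching of size at least $(1-105\epsilon)\mu/2$ can be found in $O(|C|/\epsilon^4)$ time.*

*Proof.* Reduce $z$ at vertices where it exceeds $1+2\epsilon$, until none does. The total reduction is at most the total excess, so afterwards $\sum_{v\in S}z(v)$ is at least the original value of $\mathrm{val}(z)$.

Divide by $1+2\epsilon$ to get a fractional matching with entries at most $\epsilon$. Any $k$ vertices span weight at most
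$$\min\{k/2,\ \epsilon k(k-1)/2\}\le(1+\epsilon)(k-1)/2,$$
as one sees by comparing $\epsilon(k-1)$ with $1$. After a further division by $1+\epsilon$, Edmonds' theorem applies.

Run the Duan–Pettie algorithm on the support of the sketch, giving $e$ the weight $|e\cap S|$. The resulting matching covers at least
$$(1-4\epsilon)\bigl(|S|-17\epsilon|C|\bigr)\ge|S|-21\epsilon|C|$$
vertices of $S$. Extend it greedily over the edges kept by $C\setminus S$, of which there are at most $2|C|/\theta$. Call the result $M'$.

Every edge now has an endpoint that is matched or lies in $S$. Thus $\mu\le2|M'|+21\epsilon|C|\le2|M'|+105\epsilon\mu$. ∎

It remains to find a sketch. Each vertex stores the edges it keeps in one array, and its other edges in a second array. An edge is removed by moving the last entry into its place. So each step of Section 5.1 changes $O(1)$ array positions.

### 5.3 Large covers

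**Lemma 5.4.** *In $O(|C|/\epsilon^2)$ time one can find a sketch or report failure. The probability of failure is $e^{-\Omega(|C|)}$.*

*Proof.* For each $v$ with $c_v\le2\theta$, let $k_v$ be the largest power of two not exceeding $\epsilon^2/c_v$. Cut the array of edges kept by $v$ into groups of $k_v$ positions, padding the last group. There are at most $5/\epsilon^2$ groups per vertex.

Choose one position from each group, uniformly and independently. If it holds an edge $e$, set $z_e=k_vx_e\le\epsilon^2$. All other entries of $z$ are zero.

An edge at a vertex of $S$ has weight at most $\theta$, so its keeper has cap at most $2\theta$. Hence $\mathbb E\,z(v)=x(v)$ for $v\in S$, and $\mathbb E\,z(v)\le x(v)\le1$ for every $v$.

Each $z(v)$ is a sum of independent terms in $[0,\epsilon^2]$, so its variance is at most $\epsilon^2x(v)$. Using $(r-a)_+\le r^2/(4a)$ for $a>0$, we get
$$\mathbb E\,\bigl(z(v)-1-2\epsilon\bigr)_+\le\epsilon x(v)/8 .$$
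Since $\sum_vx(v)\le2|C|$, it follows that $\mathbb E\,\mathrm{val}(z)\ge|S|-4\epsilon|C|$.

McDiarmid's inequality [17] concerns a function of $k$ independent variables, each of which can change it by at most $d$. Such a function falls $\lambda$ below its mean with probability at most $\exp(-2\lambda^2/(kd^2))$. Here $k\le5|C|/\epsilon^2$, $d=O(\epsilon^2)$, and $\lambda=13\epsilon|C|$, which gives the stated probability. We compute $\mathrm{val}(z)$ to detect failure. ∎

### 5.4 The timeline

Fix a parameter $N$. The timeline is maintained at all times, but it is used for extraction only when $|C|\le N$. Let $B$ be a power of two. Let $P=B^h$ be the least power of $B$ that is at least $\max\{N/\epsilon,1/\theta\}$. We use two settings:

- $N=\mathrm{polylog}(n)$ and $B=2^{\lceil(\log\log n)/2\rceil}$, so that $P=\mathrm{polylog}(n)$ and $h=O(1)$;
- $N=n$ and $B=2$, so that $h=O(\log n)$.

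**Reducing the universe.** Set $y_e=\max\{x_e,1/P\}$ if all three of the following conditions hold, and $y_e=0$ otherwise:

1. $x_e\le\theta$;
2. $e$ is among the first $P$ edges kept by its keeper;
3. $e$ is among the first $N$ entries in the second array of its other endpoint.

**Lemma 5.5.** *Every vertex has $y(v)\le1+\epsilon$. If $|C|\le N$, every $v\in S$ has $y(v)\ge1-4\epsilon$.*

*Proof.* If $c_v>1/P$, the edges kept by $v$ already weigh at least $1/P$. At most $N$ other edges are rounded up, so $y(v)\le x(v)+N/P\le1+\epsilon$. If $c_v\le1/P$, at most $P+N$ edges at $v$ have nonzero $y_e$, and each has $y_e=1/P$.

Now let $|C|\le N$ and $v\in S$. Condition 1 holds for all edges at $v$. Condition 3 holds for every edge, since a vertex has at most one edge to each keeper.

If $v$ keeps more than $P$ edges, then $y(v)\ge1$. Otherwise, only edges kept by other vertices can be dropped, and there are at most $N$ of these. The keeper of a dropped edge keeps more than $P$ edges, so its cap is at most $1/P$. Thus $y(v)\ge x(v)-N/P\ge1-4\epsilon$. ∎

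**Placing the edges.** The timeline is $\{0,\dots,P-1\}$. A *cell* is an aligned interval whose length is a power of two. Write $|I|$ for the fraction of the timeline occupied by $I$.

An edge with $y_e=\omega_e2^{-i}$, where $1\le\omega_e<2$, is placed on a cell $I_e$ with $|I_e|=2^{-i}$. Define
$$f_v(p)=\sum_{e\ni v,\ p\in I_e}\omega_e .$$
The mean of $f_v$ over the timeline is $y(v)$.

To place $e=uv$, we choose a cell on which the current mean of $f_u+f_v$ is at most its mean over the whole timeline. At the end of a batch, we first remove all edges whose $y_e$ has changed or that were deleted, and then place the new ones. By Lemma 5.5, the mean on the chosen cell is at most $2(1+\epsilon)$.

Expand the squares $f_v^2$, and charge each pair of adjacent edges to the one placed later. With $p$ uniform, this gives
$$\sum_v\mathbb E_p\,f_v(p)^2\le\sum_e\bigl(2\omega_ey_e+4(1+\epsilon)y_e\bigr)\le(8+4\epsilon)(1+\epsilon)|C|\le9|C| . \tag{2}$$
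Removing an edge only removes charges, so (2) holds for any sequence of updates.

**Representation.** The cells with $1,B,\dots,B^h$ points are the *nodes* of a $B$-ary tree. For a node $Y$, let $f_v^Y$ be the part of $f_v$ due to edges whose cells are proper subsets of $Y$. Then $f_v-f_v^Y$ is constant on $Y$.

For each vertex $v$ and internal node $Y$, we store a *block* containing:

- for each of the $2B-2$ cells $I\subsetneq Y$ that are unions of children of $Y$, the sum of $\omega_e$ over the edges at $v$ placed on $I$;
- for each child $Y'$, the means of $f_v^{Y'}$ and $(f_v^{Y'})^2$ on $Y'$.

The block determines the vectors $G_v(Y)$ and $H_v(Y)$, which list the means of $f_v^Y$ and $(f_v^Y)^2$ on the children of $Y$. It therefore also determines the entries for $Y$ in the parent's block.

We also store $Q(Y)=\sum_vH_v(Y)$ and a list of the edges on each cell. For each $Y$, a bit-vector marks which of its $2B-2$ lists are nonempty.

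Adding or removing an edge recomputes at most $h$ blocks per endpoint, from the bottom up, and adjusts $Q$ by the differences. To place $uv$, descend from the root, always to a child minimizing $G_u+G_v$. At the last node, take the best aligned group of children of the required length. The mean of $f_u+f_v$ never increases during this descent.

**Analysis.** All stored numbers are multiples of $\delta^2/P$. Those in a block are at most $\mathrm{poly}(P)$, since a vertex has at most $2P$ edges on the timeline. The entries of $Q$ are also at most $\mathrm{poly}(P)$ when $|C|\le N$. We store them modulo a sufficiently large power of $P$, so they are exact whenever they are used. Thus a block or vector occupies $O(B\log P)$ bits.

In the first setting this is $o(\log n)$ bits. Any operation on a constant number of blocks, vectors, and $O(\log P)$-bit scalars is then one lookup in a table of size $n^{o(1)}$. In the second setting a block occupies $O(1)$ words. In both settings, placing or removing an edge takes $O(h)$ time.

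### 5.5 Small covers

**Lemma 5.6.** *If $|C|\le N$, a sketch can be found deterministically in $O(h|C|/\epsilon^4)$ time.*

*Proof.* Let $\alpha=1/\epsilon$ and $g=\alpha^2$. Let $m_v$ be the value of $y(v)$ at the start. We perform $g$ rounds. Each round chooses a point $p$ and moves all edges whose cells contain $p$ from the timeline into a set $R$. After the last round, these edges are placed on the timeline again.

After $j$ rounds, let $Z_v$ be the sum of $\omega_e$ over the edges of $R$ at $v$, and put
$$D_v=Z_v-jm_v,\qquad \Psi=\sum_v(D_v)_+^2-\alpha\sum_{v\in S}D_v .$$
The next round chooses a point at which
$$J(p)=\sum_vf_v(p)^2+2\sum_v(D_v)_+f_v(p)-\alpha\sum_{v\in S}f_v(p)$$
is at most its mean. Here $f_v$ counts only the edges still on the timeline.

*The potential.* We show by induction that $\Psi\le13j|C|$ after $j$ rounds.

First, this bound limits the size of $R$. Since $\alpha(D_v)_+\le(g+(D_v)_+^2)/2$, it gives $\sum_v(D_v)_+^2\le27g|C|$. By Cauchy–Schwarz, $\sum_{v\in C}(D_v)_+\le6\epsilon g|C|$. Each edge of $R$ has a keeper and has $\omega_e\ge1$, so
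$$|R|\le\sum_{v\in C}Z_v\le2g|C| . \tag{3}$$

Let $m'_v\le m_v$ be the current mean of $f_v$. Every edge has $y_e\le\theta$, so by (3),
$$\alpha\sum_v(m_v-m'_v)\le2\alpha\theta|R|\le|C| .$$
Also $\sum_vm_v^2\le2(1+\epsilon)^2|C|\le3|C|$. For $f,m\ge0$ we have
$$(D+f-m)_+^2\le(D)_+^2+2(D)_+(f-m)+f^2+m^2 .$$
Therefore the next round increases $\Psi$ by at most
$$J(p)-2\sum_v(D_v)_+m_v+\alpha\sum_{v\in S}m_v+3|C| .$$
By (2) and the choice of $p$,
$$J(p)\le9|C|+2\sum_v(D_v)_+m'_v-\alpha\sum_{v\in S}m'_v .$$
The increase is thus at most $9|C|+|C|+3|C|=13|C|$, which completes the induction.

*The sketch.* After the last round, set $z_e=\omega_e/g\le2\epsilon^2$ for $e\in R$. The support is small enough by (3). We have $z(v)=m_v+D_v/g$ and $m_v\le1+\epsilon$, so
$$\bigl(z(v)-1-2\epsilon\bigr)_+\le\frac{(D_v-\alpha)_+}{g}\le\frac{(D_v)_+^2}{4\alpha g}.$$
With Lemma 5.5, this gives
$$\mathrm{val}(z)\ge\sum_{v\in S}m_v-\frac{\Psi}{\alpha g}\ge(1-4\epsilon)|S|-13\epsilon|C|\ge|S|-17\epsilon|C| .$$

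*Finding $p$.* Write $J=\sum_v(f_v^2+a_vf_v)$. The coefficient $a_v$ is nonzero only on $S$ and on endpoints of edges in $R$.

We descend the tree. At a node $Y$, let $K_v$ be the constant value of $f_v-f_v^Y$ on $Y$. Up to a common additive constant, the means of $J$ on the children of $Y$ are the entries of
$$Q(Y)+\sum_v(a_v+2K_v)\,G_v(Y).$$
Move to a child with the least entry, so that the mean of $J$ does not increase. Use the bit-vector of $Y$ to list the edges whose cells contain that child but not $Y$, and update $K_v$ at their endpoints.

Every listed edge enters $R$ at the end of the round. By (3), the sum above therefore has $O(g|C|)$ nonzero terms. All its numbers have $O(\log P)$ bits, so each term takes constant time. A round takes $O(hg|C|)$ time, including the removals. The total for $g$ rounds is $O(h|C|/\epsilon^4)$. ∎

### 5.6 The full structure

Apply runs the algorithm of Lemma 5.2 on the batch and then brings the timeline up to date. This takes $O(h(t/\epsilon^3+|C|/\epsilon))$ time.

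Extract finds a sketch by Lemma 5.6 if $|C|\le N$, and by Lemma 5.4 otherwise. It then applies Lemma 5.3.

Recall that $|C|\le5\mu$. The three variants of Lemma 5.1 use $N=\lceil\log^2n\rceil$, $N=n$, and $N=\lceil5\log^cn\rceil$, respectively. The first samples only when $|C|>\log^2n$, so it fails with probability $n^{-\Omega(\log n)}$. The other two never sample. This proves Lemma 5.1. ∎

## 6 Conclusions

A $(2+\epsilon)$-approximate matching can be maintained with a worst-case update time independent of the size of the graph. Approximation removes a logarithm in two places. Floating-point bids let a vertex find its heaviest edge in constant time. Rounding tiny weights shortens the timeline enough to search it a word at a time, exactly when random sampling is too weak.

We have not obtained constant time deterministically for matchings of every size. That would follow from a constant-time replacement for the timeline when $N=n$. Our method also does not keep the matching exactly maximal, and we have not optimized the space or the dependence on $\epsilon$.
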